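\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\ft}{{\mathfrak t}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\begin{document}

\title[A maximal torus theorem for monotone toric manifolds]
{A maximal torus theorem for the Hamiltonian groups of monotone toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Hamiltonian torus action on a monotone toric manifold,
in any dimension, has the integral equivariant cohomology and the equivariant
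Chern classes of a subaction of the toric action. This subaction is canonical
up to the Weyl group.
\end{abstract}

\maketitle

Let $T$ be a maximal torus in a compact connected Lie group. Every
homomorphism from a torus to the group can be conjugated into $T$, and
the result is unique up to the Weyl group. We ask how much of this survives
in the group $\Ham(X,\omega)$ of Hamiltonian diffeomorphisms of a
symplectic manifold.

Throughout, $(X,\omega)$ is a compact connected symplectic manifold of
dimension $2n$ with an effective Hamiltonian action of an $n$-dimensional
torus $T$. We assume that $X$ is \emph{monotone}: $[\omega]$ is a positive
multiple of $c_1(X)$. These are the smooth toric Fano varieties with their
anticanonical forms. We normalize all moment maps so that the equivariant
symplectic class is a multiple of the equivariant first Chern class.

Let $\Delta\subset\ft^*$ be the moment polytope, let $X_1,\dots,X_N$ be the
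preimages of its facets, and let $D_i\in H^2(X;\Z)$ be the Poincar\'e dual of
$X_i$. Write $\cD$ for the set of distinct classes among the $D_i$, and $m_D$
for the number of times that $D\in\cD$ occurs. The \emph{Weyl group}
$W=\prod_{D}\mathfrak S_{m_D}$ consists of the permutations of the facets that
preserve their classes. It acts on $T$. In Delzant's construction, $W$ is the
Weyl group of a compact connected group $G$ with $T\subset G\subset\Ham(X,\omega)$,
namely, a quotient of $\prod_D U(m_D)$.

An action of a torus $S$ on $X$ is \emph{linear} if it is given by a
homomorphism $S\to T$. We write $X_\alpha$ for $X$ equipped with an
action $\alpha$.

\begin{Theorem}\label{main}
Let $\alpha$ be a Hamiltonian action of a torus $S$ on $(X,\omega)$. Then there
exist a homomorphism $\rho\colon S\to T$ and an isomorphism of
$H^*(BS;\Z)$-algebras
\[
\theta\colon H^*_S(X_\rho;\Z)\longrightarrow H^*_S(X_\alpha;\Z)
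\]
that induces the identity on $H^*(X;\Z)$ and preserves all equivariant Chern
classes.

Moreover, $\rho$ can be chosen so that its $W$-orbit depends only on the
conjugacy class of $\alpha$ under $\Ham(X,\omega)$, and is the orbit of $\alpha$
if $\alpha$ is linear.
\end{Theorem}

There is no assumption on the dimension of $S$ or on its fixed point set.

\begin{Corollary}\label{data}
Let $\alpha$ and $\rho$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item The fixed components of $\alpha$ and of $\rho$ are in bijection.
Corresponding components have the same rational cohomology ring, isotropy
weights, and moment map value. In particular, the moment image of $\alpha$ is
the projection $\rho^*(\Delta)$, and $\alpha$ is effective exactly if $\rho$ is
injective.
\item For each closed subgroup $H\subset S$, the components of the two $H$-fixed
sets are in a bijection that preserves dimensions and moment images.
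\item The two actions have the same Duistermaat--Heckman measure, and they are
equivariantly cobordant as stably complex manifolds.
\end{enumerate}
\end{Corollary}

\begin{Corollary}\label{groups}
\begin{enumerate}
\item Two homomorphisms $S\to T$ that are conjugate in $\Ham(X,\omega)$ are
conjugate under $W$.
\item The Weyl group of every compact connected Lie subgroup of $\Ham(X,\omega)$
embeds in $W$. For $k\ge2$, there is such a subgroup locally isomorphic to
$\SU(k)$ if and only if $m_D\ge k$ for some $D$.
\item Every $n$-dimensional torus in $\Ham(X,\omega)$ is conjugate to $T$ by a
symplectomorphism.
\end{enumerate}
\end{Corollary}

\begin{Remark}
Karshon \cite{K} counted the conjugacy classes of maximal tori for Hirzebruch
surfaces. When $S^2\times S^2$ has factors of areas $a\ge b$, there are
$\lceil a/b\rceil$ classes. For every $a>b$, one of them has a moment image
which is not a parallelogram. So Theorem~\ref{main} fails for forms arbitrarily
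close to the monotone one. It also fails for smooth actions, by Petrie's circle
actions on $\CP^3$ \cite{Pe}.

When $\dim S<n$, we do not claim that $\alpha$ and $\rho$ are conjugate.
\end{Remark}

\begin{Remark}
In dimension four there are finitely many maximal tori up to symplectomorphism
\cite{KKP,Pi}. In all dimensions, Borisov and McDuff proved that there are
finitely many toric actions \cite{M}. McDuff asked there whether a monotone
manifold can have more than one; this is the case $\dim S=n$ of our problem.
For $\dim S=n-1$, Charton, Sabatini and Sepe \cite{CSS} showed that an action on
a monotone manifold extends to a toric action if no reduced space is a point.
For circle actions on $\CP^n$ with isolated fixed points, the statement about
weights in Corollary~\ref{data} goes back to Hattori \cite{Ha}.
\end{Remark}

We deduce Theorem~\ref{main} from a statement about bundles. A \emph{primitive
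collection} is a minimal set $P\subset\{1,\dots,N\}$ for which
$\bigcap_{i\in P}X_i$ is empty. The ring $H^*(X)$ is generated by $H^2(X)$, with
the relations $\prod_{i\in P}D_i=0$. If $D_i=D_j$, then $i$ and $j$ lie in the
same primitive collections, as we recall below. So we may write these relations
as $\prod_{D\in P}D^{m_D}=0$.

\begin{Theorem}\label{bundles}
Let $E\to B$ be a bundle with fiber $X$ and structure group $\Ham(X,\omega)$ over
a closed connected oriented manifold. Then $H^2(E;\Q)\to H^2(X;\Q)$ has a linear
section $a\mapsto\tilde a$. Given such a section, there are polynomials
\[
f_D(x)=x^{m_D}+c_{D,1}x^{m_D-1}+\dots+c_{D,m_D},\qquad c_{D,k}\in H^{2k}(B;\Q),
\]
such that $H^*(E;\Q)$ is generated over $H^*(B;\Q)$ by the classes $\tilde a$,
with the defining relations
\begin{equation}\label{SR}
\prod_{D\in P}f_D(\tilde D)=0\qquad\text{for all primitive collections }P.
\end{equation}
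The $f_D$ can be chosen naturally under pullback of bundles, and so that a change
$\tilde D\mapsto\tilde D+\lambda$ of the section replaces $f_D(x)$ by
$f_D(x-\lambda)$.
\end{Theorem}

\begin{Remark}
This is the formula that holds for a bundle associated to vector bundles of ranks
$m_D$, whose Chern classes are then the $c_{D,k}$. Gromov--Witten invariants of
families were used to constrain symplectic bundles by Seidel \cite{Se}, for
$\CP^a\times\CP^b$, and by L\^e and Ono \cite{LO}. We use the whole quantum
connection of the family. By Givental's theorem \cite{Gi}, its restriction to a
fiber is hypergeometric. We show that monotonicity forces the connection of the
family to be hypergeometric too.
\end{Remark}

We collect some facts about toric manifolds; see \cite{B,CLS}. Let
$v_1,\dots,v_N\in\ft$ be the primitive inward normals of $\Delta$. The lattice
$\Lambda=H_2(X;\Z)$ is identified, through $\beta_i=D_i\cdot\beta$, with the lattice
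of integer relations $\sum\beta_iv_i=0$, and $c_1(\beta)=\sum\beta_i$. We write
$\beta\ge0$ if all $\beta_i\geq0$. The class $\gamma_0$ dual to $c_1^{n-1}$ has
all its entries positive. The classes of the facets that miss a given vertex form
a basis of $H^2(X;\Z)$. It follows that each $D\in\cD$ is primitive, and that no
two elements of $\cD$ are proportional.

For each primitive collection $P$ there is a class $\beta_P$ whose entries are $1$
on $P$ and non-positive off $P$. This is why $P$ depends only on the classes
$D_i$. Since $X$ is Fano, $c_1(\beta_P)>0$. Finally, the normals to facets with a
common point are linearly independent, so
\begin{equation}\label{support}
\text{if }\beta\ne0,\text{ then }\{i\mid\beta_i\ne0\}\text{ contains a primitive collection.}
\end{equation}

Now let $E\to B$ be as in Theorem~\ref{bundles}, and use rational coefficients. In
the Serre spectral sequence, the only differential that can be non-zero on
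$H^2(X)$ is $d_3$. It kills $c_1$, which extends to the vertical tangent bundle.
Applying $d_3$ to $a\,c_1^n=0$ gives $d_3a=0$ for all $a\in H^2(X)$. (This is
Blanchard's argument.) So the section $a\mapsto\tilde a$ exists, and the
Leray--Hirsch theorem applies. Put $R^j=H^{2j}(B)$ and $R=\bigoplus R^j$. Then
$H^{\rm even}(E)$ is a free $R$-module whose reduction modulo $R^{>0}$ is $H^*(X)$.

We use the fiberwise quantum product on $H^{\rm even}(E)\otimes\Q[\Lambda]$,
\[
x*y=xy+\sum_{c_1(\beta)>0}(x*y)_\beta\,q^\beta ,
\]
which counts pseudoholomorphic spheres in the fibers \cite{GK,Lu,LO}. Every
non-constant sphere has positive Chern number. So the pseudocycle construction of
\cite{MS} applies whatever the dimension of $B$, and the sum is finite. The
product is $R$-bilinear, commutative, associative, and natural under pullback. It
is graded, if $H^{2k}$ has degree $k$ and $q^\beta$ has degree $c_1(\beta)$. It
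satisfies the divisor axiom: for $\beta\ne0$, the operator
$(\tilde a*\,\cdot\,)_\beta$ is $a\cdot\beta$ times an operator independent of $a$.

Let $z$ be a variable of degree one, and put
$\cQ=H^{\rm even}(E)\otimes\Q[z]\otimes\Q[\Lambda]$. The operators
\[
\nabla_a(q^\beta x)=q^\beta\bigl(z\,(a\cdot\beta)\,x+\tilde a*x\bigr),\qquad a\in H^2(X),
\]
commute, by associativity and the divisor axiom. They make $\cQ$ a graded module
over $A=R\otimes A_0$, where $A_0=\Sym(H^2(X))[z]$ and $a$ acts as $\nabla_a$. Let
$\tau_\beta$ be the automorphism $a\mapsto a-z(a\cdot\beta)$ of $A$. Then
\begin{equation}\label{shift}
q^\beta\,g=\tau_\beta(g)\,q^\beta\qquad(g\in A)
\end{equation}
as operators on $\cQ$. The quotient $\cQ_0=\cQ/R^{>0}\cQ$ is the same module for
$B$ a point. Let $K_0$ be the fraction field of $A_0$, and put $K=R\otimes K_0$.

A \emph{system} $f$ consists of polynomials $f_D\in R[x,z]$, for $D\in\cD$,
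homogeneous of degree $m_D$, with $f_D\equiv x^{m_D}$ modulo $R^{>0}$. For a
system $f$ and $\beta\in\Lambda$, define a unit of $K$ by
\[
r^f_\beta=\prod_{D\in\cD}\ \prod_{k=0}^{D\cdot\beta-1}f_D(D-kz,z).
\]
Here, for $b<0$, the symbol $\prod_{k=0}^{b-1}$ means the inverse of
$\prod_{k=b}^{-1}$. We use the analogous convention for sums. Then
$r^f_{\beta+\beta'}=r^f_\beta\,\tau_\beta(r^f_{\beta'})$. Write $r^0_\beta$ for the
case $f_D=x^{m_D}$.

Let $M\subset K_0$ be the $A_0$-module of rational functions whose only poles lie
along the hyperplanes $D+kz=0$, for $D\in\cD$ and integers $k\ge1$, and have order
at most $m_D$.

\begin{Lemma}\label{fiber}
There is an isomorphism of graded $A_0$-modules $\cQ_0\cong M$ that takes
$q^\beta\cdot1$ to $r^0_\beta$ for all $\beta\in\Lambda$.
\end{Lemma}

\begin{proof}
Consider the series
\[
I=\sum_\beta q^\beta I_\beta,\qquad
I_\beta=\prod_{i=1}^N\frac{\prod_{k\le0}(D_i+kz)}{\prod_{k\le\beta_i}(D_i+kz)}
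\ \in H^*(X)[z^{\pm1}],
\]
and let $a\in H^2(X)$ act on its $q^\beta$ term as multiplication by
$a+z(a\cdot\beta)$. Givental's mirror theorem \cite{Gi} says that, for a toric
Fano manifold, $I$ is the small $J$-function.\footnote{No change of variables is
needed. For an effective $\beta\ne0$, the term $I_\beta$ could involve $z^{-1}$
only if $\beta\ge0$ and $c_1(\beta)=1$, and then some $v_i$ would vanish.}
Hence a finite sum of operators $q^\beta g$, with $g\in A_0$, annihilates
$1\in\cQ_0$ if and only if it annihilates $I$.

For $\gamma\ge0$, comparing coefficients gives $r^0_\gamma I=q^\gamma I$. So
$q^\gamma\cdot1=r^0_\gamma\cdot1$. Also, $I_\beta$ is invertible for $\beta\ge0$.
If $g\in A_0$ annihilates $I$, then the polynomial $g$ vanishes at $(z\beta,z)$ for
all $\beta\ge0$, and so $g=0$. Thus $A_0\cdot1$ is free.

The ring $H^*(X)$ is generated in degree two, and quantum corrections lower the
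cohomological degree. By induction on this degree, the elements $q^\beta\cdot1$
generate $\cQ_0$ over $A_0$. For each $\beta$ we have $\beta+l\gamma_0\ge0$ for large
$l$. Therefore $\cQ_0$ is the increasing union of the free modules
\[
q^{-l\gamma_0}A_0\cdot1=A_0\,q^{-l\gamma_0}\cdot1 .
\]
So $\cQ_0$ embeds in $K_0$, with $1\mapsto1$. By \eqref{shift}, the equality
$q^\beta\cdot1=r^0_\beta$ extends from the classes $\beta\ge0$ to the group that they
generate, which is $\Lambda$. The image is $\bigcup_lA_0\,r^0_{-l\gamma_0}=M$.
\end{proof}

The next lemma is an additive form of the Ore--Sato theorem on hypergeometric
cocycles (see \cite{LS}), with control of the poles. In it we set $z=1$, so that
$M$ consists of rational functions on the affine space $\Lambda\otimes\Q$.

\begin{Lemma}\label{cocycle}
Let $G_\beta$, for $\beta\in\Lambda$, be rational functions with
$G_{\beta+\beta'}=G_\beta+\tau_\beta G_{\beta'}$. Suppose that
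$G_\gamma\in\tau_\gamma M$ for all $\gamma\ge0$. Then there exist $F\in M$ and
constants $c_{D,e}$ such that
\begin{equation}\label{decomp}
G_\beta=\tau_\beta F-F+\sum_{D\in\cD}\ \sum_{e=1}^{m_D}c_{D,e}
\sum_{k=0}^{D\cdot\beta-1}\frac1{(D-k)^e}\qquad\text{for all }\beta.
\end{equation}
\end{Lemma}

\begin{proof}
We have $G_\beta=G_{\beta+\gamma}-\tau_\beta G_\gamma$, and we can choose $\gamma\geq 0$
with $\beta+\gamma\ge0$. So the poles of $G_\beta$ lie on finitely many of the
hyperplanes $\Pi_{D,k}=\{D+k=0\}$, $k\in\Z$. Put
\[
\Psi_L=-G_{-L\gamma_0}=\sum_{l=1}^L\tau_{-l\gamma_0}G_{\gamma_0}.
\]
The $l$th term lies in $M$, and it has no pole along $\Pi_{D,k}$ for $k<l$. Hence the
principal part of $\Psi_L$ along $\Pi_{D,k}$ is independent of $L\ge k$. Call it
$\Psi^{D,k}$; it vanishes for $k\le0$. The cocycle identity gives
\[
G_\beta=\tau_\beta\Psi_L-\Psi_L+\tau_{-L\gamma_0}G_\beta .
\]
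The last term is regular along $\Pi_{D,k}$ for large $L$. So the principal part of
$G_\beta$ along $\Pi_{D,k}$ is
\begin{equation}\label{pp}
\tau_\beta\Psi^{D,\,k+D\cdot\beta}-\Psi^{D,k}.
\end{equation}

Fix $D$. Choose a basis of $\Lambda$ consisting of a basis of $\ker D$ and one class
on which $D$ equals $1$. For $\beta$ in this basis, \eqref{pp} vanishes for all $k$
beyond some $k_0\geq1$, which we take to be the same for all $D$. Write
$\Psi^{D,k}=\sum_{e=1}^{m_D}c_e\,(D+k)^{-e}$, where the $c_e$ are rational functions
of the remaining coordinates. For $k\ge k_0$, the $c_e$ are periodic under $\ker D$,
hence constant. By the last basis vector, they are independent of $k$. Call them
$c_{D,e}$.

For $L\ge k_0$, put
\[
F_L=\Psi_L-\sum_{D,e}\ \sum_{k=1}^Lc_{D,e}\,(D+k)^{-e}\ \in M.
\]
The principal parts of $F_L$ along $\Pi_{D,k}$ are independent of $L$ for $k<k_0$, and
they vanish for $k_0\le k\le L$. Let $U_L$ be the complement of the finitely many
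polar hyperplanes of $F_L$ that have $k>L$. The Zariski open sets $U_L$ cover the
affine space, and $F_L-F_{L'}$ is regular on $U_L\cap U_{L'}$. The structure sheaf
of an affine space has no first cohomology. So there is a rational function $F$
such that $F-F_L$ is regular on $U_L$ for each $L$. Then $F\in M$.

By \eqref{pp}, the two sides of \eqref{decomp} now have the same principal parts.
Their difference is a cocycle with polynomial values. Such a cocycle is the
coboundary of a polynomial: in one variable the difference operator is onto, and
the general case follows by the K\"unneth formula. Add this polynomial to $F$.
\end{proof}

We restore the variable $z$. The module $\cQ$ is filtered by the submodules
$R^{\ge j}\cQ$, with quotients $R^j\otimes\cQ_0$. By Lemma~\ref{fiber}, $\cQ$ has no
$A_0$-torsion, and $\cQ\otimes_{A_0}K_0$ is the free $K$-module generated by $1$. We
therefore regard $\cQ$ as a submodule of $K$. The same applies to each quotient
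$\cQ/R^{\ge j}\cQ$. Put $r_\beta=q^\beta\cdot1\in K$. It is homogeneous of degree
$c_1(\beta)$, and $q^\beta$ acts by $g\mapsto r_\beta\,\tau_\beta(g)$.

\begin{Lemma}\label{rigid}
There is a unique system $f$ such that $r_\beta=r^f_\beta$ for all $\beta\in\Lambda$.
\end{Lemma}

\begin{proof}
We construct $f$ one degree of $R$ at a time. By Lemma~\ref{fiber},
$r_\beta\equiv r^0_\beta$ modulo $R^{\ge1}$. Suppose that $j\ge1$ and that
$r_\beta\equiv r^f_\beta$ modulo $R^{\ge j}$. Replace $R$ by $R/R^{>j}$. Then
\[
r_\beta=r^f_\beta\,(1+G_\beta),\qquad G_\beta\in R^j\otimes K_0,
\]
where $G$ is an additive cocycle whose components in $K_0$ have degree $-j$.

If $\gamma\ge0$, then $r^f_\gamma$ lies in $A$. So $r_\gamma-r^f_\gamma$ is an element
of $\cQ$ that vanishes modulo $R^j$, and it lies in $R^j\otimes M$. Since
$(r^0_\gamma)^{-1}M=\tau_\gamma M$, we get $G_\gamma\in R^j\otimes\tau_\gamma M$. In
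particular, no $G_\beta$ has a pole along $z=0$. Apply Lemma~\ref{cocycle} to the
components of $G$ and homogenize. This gives $c_{D,e}\in R^j$ and
$F\in R^j\otimes M[z^{-1}]$, with components of degree $-j$, such that
\begin{equation}\label{homog}
G_\beta=\tau_\beta F-F+\sum_{D,e}c_{D,e}\,z^{e-j}\sum_{k=0}^{D\cdot\beta-1}\frac1{(D-kz)^e}.
\end{equation}
Put $f'_D=f_D+\sum_ec_{D,e}\,z^{e-j}x^{m_D-e}$. For now, this may involve negative
powers of $z$. By \eqref{homog}, the element $u=1-F$ of $\cQ[z^{-1}]$ satisfies
$q^\beta u=r^{f'}_\beta u$. Taking $\beta=\beta_P$ and clearing denominators, we obtain
\begin{equation}\label{prim}
\prod_{D\in P}f'_D(D,z)\cdot u=h_P\cdot q^{\beta_P}u,\qquad h_P\in A[z^{-1}],
\end{equation}
for every primitive collection $P$.

We now use monotonicity. Expand $u$ as a finite sum $\sum q^\beta u_\beta$, with
$u_\beta\in H^{\rm even}(E)[z^{\pm1}]$. For $\beta\ne0$ we have
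$u_\beta\in R^j\otimes H^*(X)[z^{\pm1}]$. We claim that $u_\beta=0$ whenever
$\beta\ne0$ and $c_1(\beta)\le0$. If not, choose such a $\beta$ with $u_\beta\ne0$ and
with $c_1(\beta)$ minimal. Compare the coefficients of $q^\beta$ in \eqref{prim}.
Quantum corrections strictly raise $c_1$, and so does multiplication by
$q^{\beta_P}$. Hence
\[
\prod_{i\in P}(D_i+\beta_iz)\cdot u_\beta=0 .
\]
By \eqref{support}, we can choose $P$ so that all these $\beta_i$ are non-zero. The
product is then invertible in $H^*(X)[z^{\pm1}]$. This contradiction proves the claim.

Let $\cQ_0^+\subset\cQ_0$ be spanned over $H^*(X)[z]$ by $1$ and the $q^\beta$ with
$c_1(\beta)>0$. It is non-negatively graded, and its degree zero part is $\Q$. By the
claim, each non-zero component of $F$ has the form $z^{-j-d}F'$, where
$F'\in\cQ_0^+$ has degree $d\ge0$ and is not divisible by $z$. Viewed in $M$, the
element $F'$ restricts on $z=0$ to a non-zero homogeneous rational function of degree
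$d$.

If $d\ge1$, this function has a non-zero derivative in some direction $\beta$. Then
$\tau_\beta F-F$ has a pole of order at least $j+d-1\ge j$ along $z=0$. But in
\eqref{homog}, the left side has no pole along $z=0$, and the remaining terms have
poles of order at most $j-1$. So $d=0$ for every component, and $\tau_\beta F=F$.

Finally, let $e$ be minimal such that some $c_{D,e}$ is non-zero, and suppose that
$e<j$. The leading term of \eqref{homog} along $z=0$ gives
$\sum_Dc_{D,e}(D\cdot\beta)D^{-e}=0$ for all $\beta$. This is impossible, because the
functions $D^{-e}$ are linearly independent. So $f'$ is a system, and
$r_\beta=r^{f'}_\beta$. This completes the inductive step.

If two systems first differ in $R^j$, then, modulo $R^{>j}$, their values at $\gamma_0$
differ by a factor $1+G_{\gamma_0}$. Here $G_{\gamma_0}$ is the last sum in
\eqref{homog}, with the $c_{D,e}$ not all zero. Its terms have poles along distinct
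hyperplanes or of distinct orders, so it is not zero. This proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundles}]
Take the system $f$ of Lemma~\ref{rigid}. Equation \eqref{prim} holds with $f'=f$,
$u=1$ and $h_P\in A$. Its right side involves only powers $q^\beta$ with
$c_1(\beta)>0$. Take the coefficient of $q^0$ and set $z=0$. This gives \eqref{SR} for
the polynomials $f_D(x)=f_D(x,0)$.

The algebra defined by these relations maps onto $H^*(E)$. By Nakayama's lemma it is
spanned over $H^*(B)$ by $\dim H^*(X)$ elements, and $H^*(E)$ is free of this rank. So
the map is an isomorphism. The last sentence of the theorem follows from the
naturality of the quantum product and the uniqueness in Lemma~\ref{rigid}.
\end{proof}

We turn to torus actions. Let $x_i\in H^2_T(X;\Z)$ be the equivariant Poincar\'e dual
of $X_i$. Recall that
\[
H^*_T(X;\Z)=\Z[x_1,\dots,x_N]\Big/\Bigl(\prod_{i\in P}x_i\Bigr),
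\]
that a weight $\eta\in H^2(BT;\Z)$ acts as $\sum\langle\eta,v_i\rangle x_i$, and that
the total equivariant Chern class is $\prod(1+x_i)$. We also write $x_i$ for the image
of this class under a linear action. The \emph{weight} of an equivariant class of
degree two at a fixed component is its restriction to a point of that component.

For any action of a torus $S$ on $X$, the module $H^*_S(X;\Z)$ is free over
$H^*(BS;\Z)$, because $H^*(X;\Z)$ is free and lies in even degrees. By the
localization theorem, it injects into the rational equivariant cohomology of the fixed
set, and this map becomes an isomorphism over the fraction field of $H^*(BS;\Q)$.

We need one fact from Morse theory \cite{Ki}. Consider a Hamiltonian circle action on a
compact manifold, and a fixed component $F$. If a rational equivariant class vanishes on
all fixed components below $F$, then its restriction to $F$ is a multiple of the
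equivariant Euler class of the negative normal bundle. Applying this fact to isotropy
submanifolds, as we do next, is a familiar technique; see, for example, \cite{To}.

\begin{Lemma}\label{chern}
Let $\alpha$ be a Hamiltonian action of $S=S^1$ on $X$, and let $\rho$ be a linear
action. Every isomorphism of $H^*(BS;\Z)$-algebras
$\theta\colon H^*_S(X_\rho;\Z)\to H^*_S(X_\alpha;\Z)$ that induces the identity on
$H^*(X;\Z)$ preserves the equivariant Chern classes.
\end{Lemma}

\begin{proof}
Use rational coefficients. Let $t$ generate $H^2(BS;\Z)$, and put $y_i=\theta(x_i)$. By
localization, $\theta$ induces a bijection $F'\mapsto F$ from the fixed components of
$\rho$ to those of $\alpha$. A class vanishes on $F'$ exactly if its image vanishes on
$F$, and weights of classes of degree two are preserved. Since $\theta$ induces the
identity on $H^2(X)$, the moment map values at $F'$ and at $F$ differ by a constant.

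Let $d_i(F)\,t$ be the weight of $y_i$ at $F$. Then $F'$ is the intersection of those
$X_i$ for which $d_i(F)\ne0$, and these $d_i(F)$ are its normal weights. Decompose the
normal bundle of $F$ into weight bundles $\nu_w$. For a sign $\pm$ and $m\ge1$, put
\[
J^\pm_m=\{i\mid\pm d_i(F)>0,\ m\mid d_i(F)\},\qquad
\nu^\pm_m=\bigoplus_{\pm w>0,\ m\mid w}\nu_w,
\]
and $e^\pm_m(F)=|J^\pm_m|-\rank\nu^\pm_m$.

We claim that the restriction to $F$ of $\prod_{i\in J^\pm_m}y_i$ is divisible by the
Euler class of $\nu^\pm_m$. We treat the minus sign; the other is symmetric. Let $Y$ be
the component containing $F$ of the fixed set of $\alpha(\Z/m)$. The negative normal
bundle of $F$ in $Y$ is $\nu^-_m$. Let $F_1\subset Y$ be a fixed component below $F$. Then
$d_i(F_1)\equiv d_i(F)$ modulo $m$ for all $i$. So $F_1'$ lies in
\[
Y'=\bigcap_{m\nmid d_i(F)}X_i .
\]
The connected submanifold $Y'\cap\bigcap_{i\in J^-_m}X_i$ contains $F'$ with only
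positive normal weights. So $F'$ is its minimum, and it misses $F_1'$. Hence
$\prod_{i\in J^-_m}x_i$ vanishes on $F_1'$, and $\prod_{i\in J^-_m}y_i$ vanishes on $F_1$.
The claim follows from the fact recalled above, applied to $Y$. The product is non-zero on
$F$, so
\[
e^\pm_m(F)\ge0\qquad\text{for all }m.
\]

Call $F$ \emph{good} if all the $e^\pm_m(F)$ vanish. In this case, M\"obius inversion shows
that $F$ and $F'$ have the same normal weights. The quotient in the claim then has degree
zero, and it equals $1$ by comparison of the leading coefficients in $t$. By descending
induction on $|w|$, the Euler class of $\nu_w$ is $\prod_{d_i(F)=w}y_i$. This determines the
Chern classes of $\nu_w$. The Chern classes of $F$ itself are then determined by
$c(X)=\prod(1+D_i)$. We conclude that $c^S(X_\alpha)$ and $\prod(1+y_i)$ agree on every good
component. It remains to prove that all components are good.

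For $s=1,2$ there are positive numbers $\phi_s(m)$ with $|d|^s=\sum_{m\mid d}\phi_s(m)$ for
all non-zero integers $d$, namely, the Euler and Jordan totients. Let $w$ run over the normal
weights of $F$, with multiplicity. Then
\begin{align}
\sum d_i(F)-\sum w&=\sum_m\phi_1(m)\bigl(e^+_m(F)-e^-_m(F)\bigr),\label{first}\\
\sum d_i(F)^2-\sum w^2&=\sum_m\phi_2(m)\bigl(e^+_m(F)+e^-_m(F)\bigr).\label{second}
\end{align}
The class $\sum y_i-c_1^S(X_\alpha)$ is a multiple of $t$, so \eqref{first} is independent of
$F$. It is non-negative at the minimum, where all $e^-_m$ vanish, and it is non-positive at
the maximum. So it is zero, and both extrema are good. If $\rho$ is trivial, there is only
one component, and we are done.

Otherwise, let $\xi\in\ft$ generate $\rho$. The class
$\sum y_i^2-\bigl((c_1^S)^2-2c_2^S\bigr)(X_\alpha)$ vanishes in ordinary cohomology. So it equals
$t\,\theta(b)$ for a class $b\in H^2_S(X_\rho)$. By \eqref{second}, the weights of $b$ are
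non-negative, and it is enough to show that they are zero. We also know that $b$ restricts to
zero on both extrema.

Lift $b$ to $H^2_T(X)$, and represent the lift by a continuous function $h$ on $\ft$ that is
linear on each cone of the fan. The weights of $b$ are the derivatives of $h$ in the
direction $\xi$ on the maximal cones. The minimum and maximum correspond to the cones
$\sigma_+$ and $\sigma_-$ that contain $\xi$ and $-\xi$ in their relative interiors. Since
$b$ restricts to zero there, $h$ agrees on the star of $\sigma_\pm$ with a linear function
$\ell_\pm$, and $\ell_\pm(\xi)=0$.

For each $v\in\ft$, the function $s\mapsto h(v+s\xi)$ is non-decreasing. It equals
$\ell_-(v)$ for $s\ll0$ and $\ell_+(v)$ for $s\gg0$. So the linear function $\ell_+-\ell_-$
is everywhere non-negative, and hence is zero. Therefore $h$ is constant in the direction
$\xi$, and all the weights of $b$ vanish.
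\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose lifts $\tilde a\in H^2_S(X_\alpha;\Z)$ of the classes $a\in H^2(X;\Z)$, linearly in $a$.
Apply Theorem~\ref{bundles} to the Borel construction over $B=(\CP^L)^{\dim S}$, with $L$ large.
We obtain polynomials $f_D$ with coefficients in $H^*(BS;\Q)$ for which \eqref{SR} holds in
$H^*_S(X_\alpha;\Q)$. As before, these relations give a presentation of this ring.

We claim that each $f_D$ is a product of factors $x+\lambda$ with $\lambda\in H^2(BS;\Z)$. Let
$\xi$ be an element of the Lie algebra of $S$ on which no non-zero isotropy weight vanishes.
Evaluate $H^*(BS)$ at $\xi$. By localization, the resulting algebra is the cohomology of the
fixed set, and its homomorphisms to $\C$ are the evaluations at the fixed components.

Factor each evaluated polynomial $f_D$ over $\C$ as $\prod_{D_i=D}(x+\lambda_i)$. Given an index
$i_0$, choose a vertex of $\Delta$ not on the facet $i_0$. Send $\tilde D_i$ to $-\lambda_i$ for
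each facet $i$ that misses this vertex; these $D_i$ form a basis. Every primitive collection
contains such an $i$, so this defines a homomorphism to $\C$. Thus $-\lambda_{i_0}$ is the value
at $\xi$ of the weight of $\tilde D_{i_0}$ at some fixed component. There are finitely many such
weights, and $\xi$ ranges over a dense set. The claim follows.

Now write $f_D=\prod_{D_i=D}(x+\lambda_i)$ with $\lambda_i\in H^2(BS;\Z)$, and put
$y_i=\tilde D_i+\lambda_i$. These are integral lifts of the $D_i$, and $\prod_{i\in P}y_i=0$ for
every primitive collection. For $\eta\in H^2(BT;\Z)$, the class $\sum\langle\eta,v_i\rangle y_i$
vanishes in $H^2(X)$, so it lies in $H^2(BS;\Z)$. This defines a map of weight lattices, and
hence a homomorphism $\rho\colon S\to T$. The assignment $x_i\mapsto y_i$ gives a homomorphism
\[
\theta\colon H^*_S(X_\rho;\Z)=H^*_T(X;\Z)\otimes_{H^*(BT;\Z)}H^*(BS;\Z)\longrightarrow H^*_S(X_\alpha;\Z).
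\]
It is a map of free graded modules that induces the identity on $H^*(X;\Z)$, so it is an
isomorphism. A class in $H^*_S(X_\alpha;\Z)$ vanishes if it vanishes on restriction to every
circle in $S$. So, by Lemma~\ref{chern}, $\theta$ preserves the Chern classes.

By the last sentence of Theorem~\ref{bundles}, the multiset $\{y_i\mid D_i=D\}$ does not depend
on the chosen lifts. It is also natural under homomorphisms of tori and under conjugation by
$\Ham(X,\omega)$. Its orderings, for all $D$, give the $W$-orbit of $\rho$. So this orbit depends
only on the conjugacy class of $\alpha$.

To treat linear actions it is enough, by naturality, to take $\alpha$ to be the action of $T$
itself. Then $\theta$ matches the fixed points of $\rho$ with those of $T$, preserving isotropy
weights and hence normalized moment map values. So $\rho$ is an automorphism of $T$ that preserves
$\Delta$. Let $\pi$ be the permutation of the facets induced by $\rho^*$. The classes $y_i$ and
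$x_{\pi(i)}$ have the same weight at every fixed point, so they are equal. Hence $D_{\pi(i)}=D_i$,
and $\rho\in W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{data}]
By localization, $\theta$ gives a bijection $F'\mapsto F$ of fixed components. It also gives
isomorphisms of their cohomology rings over the fraction field of $H^*(BS;\Q)$. These take
$D_i|_{F'}$ to $D_i|_F$, and such classes generate $H^*(F';\Q)$. So the rational cohomology rings
agree. Restricting the Chern classes to points gives the equality of the weights and of the moment
map values. The moment image is the convex hull of these values. The kernel of an action is the
common kernel of the weights at a fixed point. This proves (1).

Suppose that $F_1$ and $F_2$ lie in one component of the fixed set of $\alpha(H)$. The weights of
each $y_i$ at $F_1$ and $F_2$ then agree on $H$. So $F_2'$ lies in every $X_i$ for which the weight
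of $x_i$ at $F_1'$ is non-trivial on $H$. The intersection of these $X_i$ is the component of the
fixed set of $\rho(H)$ that contains $F_1'$. Next, fix a generic component of the moment map. For
either action, each component of the $H$-fixed set contains exactly one $S$-fixed component that is
a local minimum on it, and this property can be read from the weights. So the two actions group the
$S$-fixed components in the same way. With (1), this proves (2).

Integration over $X$ is linear over $H^*(BS)$ and lowers degrees by $2n$. It is therefore determined
by ordinary integration, and it commutes with $\theta$. So all equivariant Chern numbers agree.
They determine the moments of the Duistermaat--Heckman measure. By \cite{LW}, they also determine
the equivariant unitary bordism class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Part (1) is the second statement of Theorem~\ref{main}. Part (3) follows from
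Corollary~\ref{data}(1) and Delzant's theorem \cite{De}.

For (2), let $S$ be a maximal torus of the subgroup and let $W'$ be its Weyl group. The group $W'$
acts on $H^2_S(X)$, and by naturality it preserves each multiset $\{y_i\mid D_i=D\}$. Since $\rho$ is
injective, the span of the $y_i$ contains $H^2(BS;\Q)$. So $W'$ permutes the distinct $y_i$
faithfully. Permuting the indices of equal $y_i$ in an order-preserving way, we obtain an embedding
$W'\to W$.

If the subgroup is locally isomorphic to $\SU(k)$, choose a $y_i$ that is not fixed by
$W'=\mathfrak S_k$, and subtract the average of its orbit. The result is a non-zero vector in the
reflection representation $H^2(BS;\Q)$, so its orbit has at least $k$ elements. Hence $m_{D_i}\ge k$.
Conversely, if $m_D\ge k$, then $G$ contains such a subgroup.
\end{proof}

\begin{Remark}
By Gromov \cite{Gr}, the inclusion $G\subset\Ham(X,\omega)$ is a homotopy equivalence for $\CP^2$ and
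for the monotone $S^2\times S^2$. Theorem~\ref{bundles} retains part of this in every dimension: the
rational cohomology ring of a Hamiltonian $X$-bundle is given by the same formula as that of a
$G$-bundle. For example, for the monotone form on $\prod\CP^{a_i}$, each defining relation involves the
generator of only one factor. For a smooth bundle, the relations can mix the generators. For
non-monotone forms on $S^2\times S^2$ they do so even for Hamiltonian bundles, and the additional
maximal tori contribute to the topology of the group \cite{AM}.
\end{Remark}

\end{document}
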